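\documentclass{amsart}
\usepackage{amssymb,amsmath,mathrsfs,enumerate}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dom}{\mathscr{O}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\M}{\mathcal{M}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[No-slip boundary conditions and vorticity]{The Navier--Stokes equations with no-slip boundary conditions and integrability of the vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we study weak solutions of the three-dimensional Navier--Stokes equations on a smooth bounded domain with no-slip boundary conditions. We show that the $L^1$-bound for the vorticity and the $L^{4/3,\infty}$-bound for the second derivatives, obtained by Constantin and Lions in the absence of boundaries, hold up to the boundary. Furthermore, we prove that the wall shear stress belongs to $L^{3/2}$ and is controlled by the energy dissipation, uniformly in the viscosity. The main tool is an $L^1$-estimate for the boundary pressure involving a power weight outside the Muckenhoupt class.
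\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Besides the energy inequality, few a priori estimates are available for weak solutions of the Navier--Stokes equations
\begin{equation}\label{eq:NS}
\left\{\begin{array}{rll}
\partial_tu+u\cdot\nabla u-\nu\Delta u+\nabla p=0,&\dv u=0,&\text{on }Q=(0,T)\times\dom,\\
u=0,&&\text{on }\Sigma=(0,T)\times\partial\dom,\\
u(0)=u_0,&&\text{on }\dom,
\end{array}\right.
\end{equation}
in three dimensions. Several of them come from the equation for the vorticity $\omega=\curl u$, in which the stretching term $\omega\cdot\nabla u$ is integrable. On the torus, Constantin \cite{Con} used this to construct solutions with $\omega\in L^\infty(0,T;L^1)$ and $\nabla^2u\in L^r$ for all $r<\frac43$. Lions \cite[Chapter 3]{Lio} improved the latter to $\nabla^2u\in L^{4/3,\infty}$. In the absence of boundaries one also has $\nabla^2p\in L^1$ (see \cite{CLMS}).

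Much less is known in the presence of a no-slip wall. Maximal regularity for the Stokes system gives $\nabla^2u,\nabla p\in L^{5/4}(Q)$ for sufficiently regular $u_0$, together with mixed-norm variants (see \cite{GS,SvW}). The refinements of Lions' estimate in \cite{VY1,Ya} stay away from the boundary. To our knowledge it has been an open problem whether the estimates of Constantin and Lions hold for \eqref{eq:NS}. Our first result shows that they do. We write $\omega_0$ for the curl of the extension of $u_0$ by zero to $\R^3$, so that a vortex sheet on the wall is allowed.

\begin{theorem}\label{thm:main}
Let $\dom\subseteq\R^3$ be a bounded $C^\infty$-domain and let $\nu,T>0$. Let $u$ be a weak solution of \eqref{eq:NS} for which $\omega_0$ is a finite measure, and set
\begin{equation}\label{eq:K}
K=\|\omega_0\|_{\M}+\int_0^T\|\nabla u\|_{L^2(\dom)}^2\,dt+T\sup_{t\le T}\|u(t)\|_{L^2(\dom)}^2 .
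\end{equation}
Then the following estimates hold, with a constant $C$ depending only on $\dom$:
\begin{enumerate}[$(1)$]
\item\label{it:p} $\|p\|_{L^1(0,T;W^{2,1}(\dom))}\le CK$, if $p$ is normalized to have mean zero.
\item\label{it:L1} $\|\omega\|_{L^\infty(0,T;L^1(\dom))}\le CK$.
\item\label{it:D2} $\nu^{2/3}\|\nabla^2u\|_{L^{4/3,4}(Q)}^{4/3}\le CK$.
\end{enumerate}
\end{theorem}

The Lorentz space $L^{4/3,4}(Q)$ is contained in $L^{4/3,\infty}(Q)$, and hence in $L^r(Q)$ for all $r<\frac43$. We note the following points.
\begin{itemize}
\item The theorem applies to every weak solution in the energy class, however it was constructed.
\item For Leray--Hopf solutions $K\le\|\omega_0\|_\M+(\frac1{2\nu}+T)\|u_0\|_{L^2}^2$. Thus the wall does not worsen the dependence on the viscosity as $\nu\to0$.
\item If $u_0$ is only square integrable, the conclusions hold on $(t_0,T)$ for every $t_0>0$, since $u(t)\in H^1_0(\dom)$ for almost all $t$.
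\end{itemize}

The main obstacle is that the wall creates vorticity. As Lighthill \cite{Lig} observed, the flux of vorticity through the wall is the tangential gradient of the pressure, up to a rotation and curvature terms. One therefore needs to show that $\nabla_{\partial\dom}\,p\in L^1(\Sigma)$. Maximal regularity does not provide this. Nor can it be obtained by a purely local argument, as the Stokes system does not smooth locally near a no-slip boundary (see \cite{Kang}).

Our approach is based on an idea of Lindemulder and Veraar \cite{LV}. They observed that the Dirichlet heat kernel has a zero of order one at the boundary. By a Schur test, this makes the heat semigroup bounded on $L^r$ with weight $\dist(\cdot,\partial\dom)^\gamma$ for $-r-1<\gamma<2r-1$, well beyond the Muckenhoupt range. As a consequence they could solve the heat equation with very rough boundary data. We refer to \cite{Hei} for the Stokes operator with such weights.

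We do not need the theorems of \cite{LV}, but we use their mechanism with $r=1$ and $\gamma=-1$. By Hardy's inequality, $u\cdot\nabla u$ is integrable against $\dist(\cdot,\partial\dom)^{-1}$. We prove that this weight is worth exactly one derivative of the pressure on the wall (see Theorem \ref{thm:pressure}). By duality this amounts to solving the Stokes system, up to lower order errors, for boundary data which have smoothness $-1$ in space and no smoothness in time.

Our second result concerns the wall shear stress $\nu\partial_nu$, whose length equals $\nu|\omega|$ on $\Sigma$.

\begin{theorem}\label{thm:wall}
Let $\dom\subseteq\R^3$ be a bounded $C^\infty$-domain and let $\nu,T>0$. Let $u$ be a weak solution of \eqref{eq:NS} with $u_0\in H^1(\dom)\cap L^2_\sigma(\dom)$. Then, with $C$ depending only on $\dom$,
\[
\int_\Sigma|\nu\partial_nu|^{3/2}\le C\nu\int_Q|\nabla u|^2+C\nu\Big(\|u_0\|_{H^1(\dom)}+T\sup_{t\le T}\|u(t)\|_{L^2(\dom)}^2\Big).
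\]
\end{theorem}

The tangential component of $u_0$ need not vanish on $\partial\dom$. Maximal regularity only gives $\partial_nu\in L^{4/3}(\Sigma)$. The exponent $\frac32$ is the one which scales like the dissipation, and it first appeared in the work of Vasseur and Yang \cite{VY2,VY3} on the inviscid limit. They proved a weak type estimate for certain local averages of the boundary vorticity, taken over boxes which depend on the solution. Theorem \ref{thm:wall} is a strong type estimate for the boundary vorticity itself. By weak compactness it has the following consequence.

\begin{corollary}
Let $u_0\in H^1(\dom)\cap L^2_\sigma(\dom)$ and let $(u^\nu)_{0<\nu\le1}$ be Leray--Hopf solutions with initial value $u_0$. Then $(\nu\partial_nu^\nu)$ is bounded in $L^{3/2}(\Sigma)$. Each of its distributional limit points $\tau$ as $\nu\to0$ is a function, and
\[
\int_\Sigma|\tau|^{3/2}\le C\limsup_{\nu\to0}\,\nu\int_Q|\nabla u^\nu|^2\le C\|u_0\|_{L^2(\dom)}^2 .
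\]
\end{corollary}

Several ingredients of the proofs are classical. The test fields in Section \ref{sec:pressure} are modelled on the half space formulas of Ukai \cite{Uk} and Maekawa \cite{Mae}. Once the flux is under control, we follow Constantin and Lions and use the truncation method of \cite{BG} and the commutator estimate of \cite{DL}. The splitting in Section \ref{sec:wall} is in the spirit of \cite{Hed}, and the summation over dyadic intervals resembles arguments in \cite{CDDD}.

Section \ref{sec:prelim} collects lower order estimates and facts on semigroups on $\partial\dom$. In Section \ref{sec:pressure} we estimate the pressure, and in Section \ref{sec:vort} we complete the proof of Theorem \ref{thm:main}. Theorem \ref{thm:wall} is proved in Section \ref{sec:wall}.

\subsubsection*{Notation}
We write $\Gamma=\partial\dom$ and $\delta=\dist(\cdot,\Gamma)$, and $n$ is the inner unit normal. The space $L^r_\sigma$ is the closure in $L^r(\dom)^3$ of the divergence free test fields, and $\|\cdot\|_\M$ is the total variation norm. The Lorentz quasinorm is given by $\|h\|_{L^{4/3,4}}^4=\int_0^\infty r^2h^*(r)^4\,dr$, where $h^*$ is the decreasing rearrangement of $|h|$. The constants in $\lesssim$ and $O(\cdot)$ depend only on $\dom$ and on auxiliary objects fixed in terms of $\dom$. Throughout the paper $q=\frac54$.

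\section{Preliminaries}\label{sec:prelim}

\subsection{Weak solutions}
A \emph{weak solution} is a weakly continuous function $u:[0,T]\to L^2_\sigma$ which belongs to $L^2(0,T;H^1_0(\dom))$, has $u(0)=u_0$, and satisfies \eqref{eq:NS} when tested against divergence free fields in $C_c^\infty(Q)$. It is a \emph{Leray--Hopf solution} if it also satisfies the energy inequality.

The function $\nu^{-1}u(t/\nu)$ is a weak solution on $(0,\nu T)$ with viscosity one and pressure $\nu^{-2}p(t/\nu)$. Theorems \ref{thm:main} and \ref{thm:wall} are invariant under this substitution. From now on we therefore assume $\nu=1$, and we fix $u$ as in Theorem \ref{thm:main}. Put $f=-u\cdot\nabla u$. Hardy's inequality gives
\begin{equation}\label{eq:hardy}
\|f/\delta\|_{L^1(Q)}\le\|u/\delta\|_{L^2(Q)}\|\nabla u\|_{L^2(Q)}\lesssim K .
\end{equation}

We need the following facts on the Stokes operator $A$ on $L^q_\sigma$ (see \cite{Gi1,Gi2,GS}). Its domain is $W^{2,q}\cap W^{1,q}_0\cap L^q_\sigma$, and $-A$ generates an exponentially stable analytic semigroup. It has maximal $L^q$-regularity on $\R_+$. Finally, $D(A^{s/2})=H^{s,q}\cap L^q_\sigma$ for $0<s<1/q$.

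\begin{lemma}\label{lem:low}
There is a pressure $p$ of mean zero such that $\partial_tu-\Delta u+\nabla p=f$ almost everywhere and
\[
\|u_0\|_{L^q}+\int_0^T\big(\|\partial_tu\|_{L^q}+\|u\|_{W^{2,q}}+\|p\|_{W^{1,q}}\big)\,dt\lesssim K .
\]
\end{lemma}

\begin{proof}
The extension of $u_0$ by zero is divergence free, so it is the convolution of $\omega_0$ with the Biot--Savart kernel. This kernel is locally in $H^{1/5,q}$, because $2+\frac15<\frac3q$. Hence $\|u_0\|_{D(A^{1/10})}\lesssim\|\omega_0\|_\M$, and therefore $\int_0^\infty\|Ae^{-tA}u_0\|_{L^q}\,dt\lesssim\|\omega_0\|_\M$.

By the inequalities of H\"older, Sobolev and Young,
\[
T^{1/5}\|f\|_{L^q(Q)}\le T^{1/5}\|u\|_{L^{10/3}(Q)}\|\nabla u\|_{L^2(Q)}\lesssim\big(T\sup_t\|u(t)\|_{L^2}^2\big)^{1/5}\|\nabla u\|_{L^2(Q)}^{8/5}\le K .
\]
Testing with eigenfunctions of $A$ shows that $u-e^{-tA}u_0$ is the solution of the Stokes problem with force $f$ and initial value zero. Maximal regularity and H\"older's inequality in time give the bounds for $u$. The bound for $p$ follows from the equation.
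\end{proof}

\subsection{Normal coordinates}
Fix $y_0\in(0,1]$ such that $(x,y)\mapsto x+yn(x)$ is a diffeomorphism from $\Gamma\times[0,y_0]$ onto a collar of $\Gamma$ on which $y=\delta$. We extend $n$ to the collar by $n=\nabla\delta$. The volume element is $J\,dx\,dy$ with $J=1+O(y)$, and
\begin{equation}\label{eq:coord}
\nabla=n\,\partial_y+(I+O(y))\nabla_\Gamma,\qquad\Delta=\partial_y^2+J^{-1}J_y\,\partial_y+\Delta_\Gamma+yL .
\end{equation}
Here $L$ is a second order operator in $x$ with smooth coefficients. Fix a smooth function $\chi(y)$ with values in $[0,1]$ which equals $1$ near $0$ and vanishes for $y\ge y_0/2$. On $\Gamma\times\R_+$, equipped with the measure $dx\,dy$, we use the model operator
\[
\Delta_0=\partial_y^2-\Lambda^2,\qquad\text{where }\Lambda=(1-\Delta_\Gamma)^{1/2}.
\]

\begin{lemma}\label{lem:model}
Let $X:\Gamma\to\R^3$ be smooth and put $w=\chi J^{1/2}X\cdot u$. Then
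\[
(\partial_t-\Delta_0)w=\chi J^{1/2}X\cdot(\partial_tu-\Delta u)+e,
\]
where $e$ vanishes for $y\ge y_0$ and $\int_0^T\|e/y\|_{L^q}\,dt\lesssim K$.
\end{lemma}

\begin{proof}
We have $J^{1/2}(\partial_y^2+J^{-1}J_y\partial_y)h=\partial_y^2(J^{1/2}h)-(J^{1/2})_{yy}h$, and $X$ does not depend on $y$. Hence \eqref{eq:coord} gives
\[
|e|\lesssim y(|\nabla^2u|+|\nabla u|)+|\nabla_\Gamma u|+|u| .
\]
Both $u$ and $\nabla_\Gamma u$ vanish at $y=0$. It remains to apply Hardy's inequality in $L^q$ and Lemma \ref{lem:low}.
\end{proof}

\subsection{Semigroups on the boundary}
In this subsection operator norms are taken either on $L^1$ or on $L^\infty$. The Gaussian bounds for the derivatives of the heat kernel on the closed surface $\Gamma$ give, for integers $m,j\ge0$,
\begin{equation}\label{eq:heat}
\|\nabla_\Gamma^m\Lambda^je^{-s\Lambda^2}\|\lesssim s^{-(m+j)/2}e^{-s/2},\qquad s>0 .
\end{equation}
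For odd $j$ one uses $\Lambda=\pi^{-1/2}\int_0^\infty s^{-1/2}\Lambda^2e^{-s\Lambda^2}ds$.

The normal derivative at the boundary of the Dirichlet heat kernel on $\R_+$ is
\[
k(s,y)=\frac{y}{2\sqrt\pi\,s^{3/2}}\,e^{-y^2/(4s)} .
\]
It satisfies $\int_0^\infty k(s,y)e^{-\lambda s}ds=e^{-y\sqrt\lambda}$ and $\int_0^\infty k(s,y)\,dy=(\pi s)^{-1/2}$, as well as
\begin{equation}\label{eq:k}
s^{-j/2}k(s,y)\lesssim y^{-j}k(s,y/\sqrt2),\qquad|\partial_yk(s,y)|\lesssim y^{-1}k(s,y/\sqrt2).
\end{equation}
For $\lambda\ge0$ and functions $h$ on $\R\times\Gamma$ define
\begin{gather*}
\sP_y=e^{-y\Lambda}=\int_0^\infty k(s,y)e^{-s\Lambda^2}ds,\\
\sH^\lambda_yh(t)=\int_0^\infty k(s,y)e^{-s(\lambda+\Lambda^2)}h(t-s)\,ds,\qquad
\sH^*_yh(t)=\int_0^\infty k(s,y)e^{-s\Lambda^2}h(t+s)\,ds .
\end{gather*}
These are commuting semigroups of positive contractions, and $\|\sH_y^\lambda\|\le e^{-y\sqrt\lambda}$. The function $\sH_y^*h$ solves $(\partial_t+\Delta_0)\sH^*_yh=0$ with boundary value $h$. By \eqref{eq:heat} and \eqref{eq:k},
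\begin{equation}\label{eq:PH}
\|\nabla_\Gamma^m\Lambda^j\sP_y\|+\|\nabla_\Gamma^m\Lambda^j\sH^*_y\|\lesssim y^{-m-j}e^{-y/2},\qquad\|\partial_y\sH_y^*\|\lesssim y^{-1}.
\end{equation}

On the Besov space $B=B^1_{1,1}(\Gamma)$ we use the equivalent norm
\[
\|h\|_B=\int_0^\infty\|\Lambda^2\sP_sh\|_{L^1(\Gamma)}\,ds
\]
(see \cite[Section 1.14.5]{Tr1} and \cite[Chapter 7]{Tr2}). We recall three standard facts:
\begin{itemize}
\item $B\hookrightarrow W^{1,1}(\Gamma)$;
\item the trace maps $W^{2,1}(\dom)$ boundedly into $B$ (see \cite{MR});
\item harmonic extension maps $B$ boundedly into $B^2_{1,1}(\dom)\hookrightarrow W^{2,1}(\dom)$ (see \cite{FR}).
\end{itemize}

For a smooth tangent field $X$ on $\Gamma$ we write $Xh=X\cdot\nabla_\Gamma h$. By \eqref{eq:heat} and duality, for $j\ge0$,
\begin{equation}\label{eq:dual}
\|\Lambda^je^{-s\Lambda^2}X\|_{L^1\to L^1}\lesssim s^{-(j+1)/2}.
\end{equation}

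\begin{lemma}\label{lem:max}
For $h\in B$ we have $\big\|\sup_{s,y>0}|e^{-s\Lambda^2}X\sP_yh|\big\|_{L^1(\Gamma)}\lesssim\|h\|_B$.
\end{lemma}

\begin{proof}
Let $g\in L^1(\Gamma)$, $r>0$ and $F(s,y)=e^{-s\Lambda^2}X\sP_{y+r}g$. Since $F$ decays exponentially in both variables, $\sup|F|\le\int_0^\infty\!\int_0^\infty|\partial_s\partial_yF|\,ds\,dy$. By \eqref{eq:PH} and \eqref{eq:dual},
\[
\|\partial_s\partial_yF\|_{L^1}=\|\Lambda^2e^{-s\Lambda^2}X\Lambda\sP_{y+r}g\|_{L^1}\lesssim\min\{(y+r)^{-4},s^{-3/2}(y+r)^{-1}\}\|g\|_{L^1}.
\]
Integration gives $\|\sup|F|\|_{L^1}\lesssim r^{-1}\|g\|_{L^1}$. Now apply this with $g=\Lambda^2\sP_rh$ in the identity $h=4\int_0^\infty r\sP_r(\Lambda^2\sP_rh)\,dr$.
\end{proof}

\section{The pressure}\label{sec:pressure}

\subsection{A dual problem with rough boundary data}
Let $\varphi\in C_c^\infty((0,\infty)\times\Sigma)$ satisfy $|\varphi|\le1$, and put
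\begin{equation}\label{eq:phi}
\phi=\int_0^\infty\Lambda\sP_s\varphi(s)\,ds .
\end{equation}
Define
\begin{align*}
\Theta&=\int_0^y\sP_{y-r}\sH^*_r\phi\,dr,&\alpha&=(\Lambda-\partial_y)\sH_y^*\phi,\\
\beta&=\sP_y\phi-\sH_y^*\phi+\Lambda\Theta,&\zeta&=\Lambda\sP_y\phi+\Lambda^2\Theta .
\end{align*}
These functions are smooth on $\R\times\Gamma\times[0,\infty)$ and vanish for $t\ge T$. On a half space, and with $\Lambda^2=-\Delta_\Gamma$, the field $\alpha n-\nabla\beta$ would solve the backward Stokes system with boundary value $(\Lambda\phi)n$. The point of the next lemma is that its constants do not depend on any derivative of $\varphi$.

\begin{lemma}\label{lem:test}
We have $\beta|_{y=0}=0$, $\zeta|_{y=0}=\Lambda\phi$ and
\begin{equation}\label{eq:ident}
(\partial_t+\Delta_0)\alpha=0,\qquad\Delta_0\Theta=-\alpha,\qquad\alpha-\beta_y=\zeta,\qquad\zeta_y=-\Lambda^2\beta .
\end{equation}
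Moreover, for $0<y\le1$,
\begin{equation}\label{eq:bounds}
\begin{gathered}
|\zeta|+|\nabla_\Gamma\beta|\lesssim y^{-1},\qquad y|\alpha|+|\beta|+|\Theta_y|\lesssim y^{-1/10},\\
|\Theta|+|\nabla_\Gamma\Theta|+y|\nabla_\Gamma^2\Theta|\lesssim1 .
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
The boundary values and the first identity are clear. Since $\Theta_y=\sH_y^*\phi-\Lambda\Theta$, we have $\Delta_0\Theta=(\partial_y-\Lambda)\sH^*_y\phi=-\alpha$, and
\[
\beta_y=-\Lambda\sP_y\phi+(\Lambda-\partial_y)\sH_y^*\phi-\Lambda^2\Theta=\alpha-\zeta,\qquad
\zeta_y=-\Lambda^2(\sP_y\phi-\sH_y^*\phi+\Lambda\Theta).
\]

Let $0\le r\le y\le1$. In the product $\sP_{y-r}\sH_r^*\sP_s$ we let all derivatives fall on the factor with the largest parameter. Then \eqref{eq:PH} gives
\[
|\nabla_\Gamma^m\Lambda^j\sP_{y-r}\sH^*_r\phi|\lesssim\int_0^\infty\frac{e^{-s/2}\,ds}{(y+s)^{m+j+1}}\lesssim
\begin{cases}y^{-m-j},&m+j\ge1,\\y^{-1/10},&m=j=0 .\end{cases}
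\]
This implies all bounds in \eqref{eq:bounds} except the one for $\alpha$. For the latter we also use $\partial_y\sH_y^*=(\partial_r\sH^*_r)|_{r=y/2}\,\sH^*_{y/2}$ and the last estimate in \eqref{eq:PH}.
\end{proof}

\subsection{The pressure on the wall}
Let $p_0$ denote the trace of $p$ on $\Sigma$. The following is the key estimate of the paper.

\begin{theorem}\label{thm:pressure}
We have $\int_0^T\|p_0\|_B\,dt\lesssim K$. In particular, $\|\nabla_\Gamma p_0\|_{L^1(\Sigma)}\lesssim K$.
\end{theorem}

\begin{proof}
For $\phi$ as in \eqref{eq:phi} we have $\int_\Sigma p_0\Lambda\phi=\int_0^\infty\!\int_\Sigma(\Lambda^2\sP_sp_0)\varphi(s)\,ds$. Taking the supremum over $\varphi$, we see that it suffices to prove $|\int_\Sigma p_0\Lambda\phi|\lesssim K$.

Consider the smooth vector field
\[
b=\chi J^{-1/2}\alpha\,n-\nabla(\chi\beta).
\]
By \eqref{eq:coord} and Lemma \ref{lem:test},
\begin{equation}\label{eq:b}
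Jb=\chi\,(\zeta n-\nabla_\Gamma\beta)+O(y^{-1/10}),\qquad|b|\lesssim y^{-1}.
\end{equation}
We estimate the three terms in
\begin{equation}\label{eq:tested}
\int_Q\nabla p\cdot b=\int_Qf\cdot b-\int_Q(\partial_tu-\Delta u)\cdot b .
\end{equation}
Below we repeatedly use that $y^{-1/10}$ belongs to $L^5=L^{q'}$ on the collar.

\medskip
{\em Step 1: The force.} By \eqref{eq:b} and \eqref{eq:hardy}, $|\int_Qf\cdot b|\lesssim\|f/\delta\|_{L^1(Q)}\lesssim K$.

\medskip
{\em Step 2: The pressure.} By \eqref{eq:coord}, \eqref{eq:b} and Lemma \ref{lem:low},
\[
\int_Q\nabla p\cdot b=\iiint\chi\,(p_y\zeta-\nabla_\Gamma p\cdot\nabla_\Gamma\beta)\,dx\,dy\,dt+O(K).
\]
We integrate by parts and use $\Delta_\Gamma\beta-\zeta_y=\beta$, which follows from \eqref{eq:ident}. The triple integral becomes
\[
-\int_\Sigma p_0\Lambda\phi+\iiint p\,(\chi\beta-\chi'\zeta)\,dx\,dy\,dt=-\int_\Sigma p_0\Lambda\phi+O(K).
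\]

\medskip
{\em Step 3: The heat operator.} The field $\partial_tu-\Delta u$ is divergence free and $\chi\beta$ vanishes on $\Gamma$. Hence $\nabla(\chi\beta)$ does not contribute to the last term of \eqref{eq:tested}. Let $w$ and $e$ be as in Lemma \ref{lem:model} with $X=n$. Then
\[
\int_Q(\partial_tu-\Delta u)\cdot b=\iiint\big((\partial_t-\Delta_0)w-e\big)\alpha\,dx\,dy\,dt .
\]
The term with $e$ is $O(K)$, because $|e\alpha|\lesssim|e/y|\,y^{-1/10}$.

On $\Gamma$ we have $u=0$ and $n\cdot\partial_yu=\dv u=0$. Thus $w=w_y=0$ at $y=0$, and integration by parts produces no terms on $\Sigma$. By \eqref{eq:ident},
\[
\iiint\alpha\,(\partial_t-\Delta_0)w\,dx\,dy\,dt=-\iint(w\alpha)|_{t=0}\,dx\,dy=\int_\dom u_0\cdot\chi J^{-1/2}n\,\Delta_0\Theta|_{t=0}.
\]

\medskip
{\em Step 4: The initial value.} Let $Z=\chi\Theta|_{t=0}\,n$. By \eqref{eq:coord} and \eqref{eq:bounds},
\[
\chi J^{-1/2}n\,\Delta_0\Theta|_{t=0}=\Delta Z+O(y^{-1/10}).
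\]
The error contributes $O(\|u_0\|_{L^q})=O(K)$. Since $u_0$ is orthogonal to gradients,
\[
\int_\dom u_0\cdot\Delta Z=-\int_\dom u_0\cdot\curl\curl Z=-\int_{\overline\dom}\curl Z\cdot d\omega_0 .
\]
Now $\curl Z=\nabla(\chi\Theta|_{t=0})\times n$ involves only tangential derivatives of $\Theta$. So it is bounded by \eqref{eq:bounds}, and the last integral is $O(\|\omega_0\|_\M)$. Inserting Steps 1--4 in \eqref{eq:tested} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} \eqref{it:p}]
Fix a time and extend $u$ by zero to a divergence free field in $H^1(\R^3)$. Let $p_1=\sum_{i,j}R_iR_j(u_iu_j)$, where the $R_i$ are the Riesz transforms. By \cite{CLMS}, the function $-\Delta p_1=\sum_{i,j}\partial_iu_j\,\partial_ju_i$ belongs to the Hardy space $\mathcal H^1(\R^3)$, with norm $\lesssim\|\nabla u\|_{L^2}^2$. Hence $\|\nabla^2p_1\|_{L^1(\R^3)}\lesssim\|\nabla u\|_{L^2}^2$. Together with $\|p_1\|_{L^3}\lesssim\|u\|_{L^6}^2$ and the trace theorem, this gives
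\[
\|p_1\|_{W^{2,1}(\dom)}+\|p_1|_\Gamma\|_B\lesssim\|\nabla u\|_{L^2}^2 .
\]
For almost every time, $p-p_1\in W^{1,q}(\dom)$ is harmonic, so it is the harmonic extension of its trace. Therefore $\|p\|_{W^{2,1}(\dom)}\lesssim\|p_0\|_B+\|\nabla u\|_{L^2}^2$. Now integrate in time and use Theorem \ref{thm:pressure}.
\end{proof}

\section{The vorticity}\label{sec:vort}

\subsection{Scalar equations with integrable data}
The next lemma is a version of the argument of Constantin and Lions. Space-time norms in it are taken over $(0,T)\times\R^3$.

\begin{lemma}\label{lem:scalar}
Let $a$ be a bounded, Lipschitz and uniformly positive definite matrix function on $\R^3$, and let $v\in L^2(0,T;H^1(\R^3)^3)$. Let $W\in L^2\cap L^1(0,T;W^{1,1}(\R^3))$ vanish outside a compact subset of $\R^3$. Assume that $\kappa_0\ge0$ and $0\le\kappa\in L^1(0,T)$ are such that
\begin{equation}\label{eq:weak}
\Big|\iint(-W\varphi_t-Wv\cdot\nabla\varphi+a\nabla W\cdot\nabla\varphi)\Big|\le\kappa_0\|\varphi(0)\|_\infty+\int_0^T\kappa(t)\|\varphi(t)\|_\infty\,dt
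\end{equation}
for all $\varphi\in C_c^\infty([0,T)\times\R^3)$. Put $M=\kappa_0+\|\kappa\|_{L^1}+\|\nabla v\|_{L^2}\|W\|_{L^2}+\|\nabla W\|_{L^1}$. Then, with constants depending only on $a$,
\[
\|W\|_{L^\infty(0,T;L^1)}\lesssim M,\qquad\|\nabla W\|_{L^{4/3,4}}^2\lesssim M\|W\|_{L^2}.
\]
\end{lemma}

\begin{proof}
Write $h_\varepsilon=\eta_\varepsilon*h$, where $\eta_\varepsilon$ is a standard even mollifier in space. For a vector field $c$ we have
\[
\dv\big(ch_\varepsilon-(ch)_\varepsilon\big)=h_\varepsilon\dv c+\int h(\cdot-z)\,\big(c-c(\cdot-z)\big)\cdot\nabla\eta_\varepsilon(z)\,dz .
\]
The $L^1$-norm of this expression is $\lesssim\|\nabla c\|_{L^r}\|h\|_{L^{r'}}$, uniformly in $\varepsilon$. We apply this with $r=2$ to the drift and with $r=\infty$ to the diffusion. Testing \eqref{eq:weak} with $\varphi_\varepsilon$, we find that $W_\varepsilon\in W^{1,1}(0,T;L^1)$ and
\[
\partial_tW_\varepsilon+\dv(vW_\varepsilon)-\dv(a\nabla W_\varepsilon)=m^\varepsilon,\qquad\|W_\varepsilon(0)\|_{L^1}+\|m^\varepsilon\|_{L^1}\lesssim M .
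\]

For $\lambda>0$ let $\Phi(s)=(\lambda^2+s^2)^{1/2}-\lambda$. Then $|\Phi'|\le1$, and both $\Phi(s)$ and $|s\Phi'(s)-\Phi(s)|$ are at most $|s|$. We multiply the equation by $\Phi'(W_\varepsilon)$ and integrate. The drift contributes $\iint(W_\varepsilon\Phi'(W_\varepsilon)-\Phi(W_\varepsilon))\dv v=O(M)$. Hence
\[
\sup_t\int\Phi(W_\varepsilon(t))+\iint\Phi''(W_\varepsilon)|\nabla W_\varepsilon|^2\lesssim M .
\]
By Fatou's lemma the same holds for $W$, with an essential supremum. Letting $\lambda\to0$ gives the first assertion. Since $\Phi''\gtrsim\lambda^{-1}$ on $[-\lambda,\lambda]$, we also obtain
\[
\iint_{|W|\le\lambda}|\nabla W|^2\lesssim M\lambda,\qquad\lambda\ge0 .
\]

Given $r>0$, choose $\lambda=W^*(r)$. Then $|\{|W|>\lambda\}|\le r$, and Chebyshev's inequality yields $(\nabla W)^*(2r)^2\lesssim MW^*(r)/r$. Therefore
\[
\int_0^\infty r^2(\nabla W)^*(r)^4\,dr\lesssim M^2\int_0^\infty W^*(r)^2\,dr=M^2\|W\|_{L^2}^2 .\qedhere
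\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:main} \eqref{it:L1} and \eqref{it:D2}}
By Lemma \ref{lem:low} and the trace theorem,
\begin{equation}\label{eq:omlow}
\|\omega\|_{L^2(Q)}^2+\|\omega\|_{L^1(0,T;W^{1,1}(\dom))}+\|\omega\|_{L^1(\Sigma)}\lesssim K .
\end{equation}
Moreover, $\omega\cdot n=0$ on $\Sigma$, because $u$ vanishes there.

\medskip
{\em Step 1: The equation for a component of $\omega$.} Let $X$ be a smooth vector field on $\overline\dom$ and put $w=X\cdot\omega$. Let $\varphi\in C_c^\infty([0,T)\times\overline\dom)$ be such that $Y=\varphi X$ is tangential on $\Gamma$. We multiply
\[
\partial_tu+\omega\times u+\curl\omega+\nabla\big(p+\tfrac12|u|^2\big)=0
\]
by $\curl Y$ and integrate over $Q$. We consider the terms in turn.

Since $u=0$ on $\Sigma$, the term $\nabla|u|^2$ does not contribute, and
\[
\int_Q\partial_tu\cdot\curl Y=-\int_Qw\varphi_t-\int_{\overline\dom}Y(0)\cdot d\omega_0 .
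\]
From $(\omega\times u)\cdot\curl Y=u\cdot(\omega\cdot\nabla)Y-\omega\cdot(u\cdot\nabla)Y$ and $\dv\omega=0$ we get
\[
\int_\dom(\omega\times u)\cdot\curl Y=-\int_\dom w\,u\cdot\nabla\varphi-\int_\dom\varphi\,\big(X\cdot(\omega\cdot\nabla)u+\omega\cdot(u\cdot\nabla)X\big).
\]
Both $\omega$ and $Y$ are tangential on $\Gamma$. Hence an integration by parts gives
\[
\int_\dom\curl\omega\cdot\curl Y=\int_\dom\nabla\omega:\nabla Y-\int_\Gamma Y\cdot(\omega\cdot\nabla)n .
\]
After one more integration by parts, the right-hand side equals $\int_\dom\nabla w\cdot\nabla\varphi$ up to an error $O(\|\omega\|_{W^{1,1}}\|\varphi\|_\infty)$. Finally,
\[
\Big|\int_\dom\nabla p\cdot\curl Y\Big|=\Big|\int_\Gamma p_0\,n\cdot\curl Y\Big|\lesssim\|\nabla_\Gamma p_0\|_{L^1(\Gamma)}\|\varphi\|_\infty .
\]
Altogether,
\begin{equation}\label{eq:comp}
\Big|\int_Q(-w\varphi_t-wu\cdot\nabla\varphi+\nabla w\cdot\nabla\varphi)\Big|\lesssim\|\omega_0\|_\M\|\varphi(0)\|_\infty+\int_0^T\kappa(t)\|\varphi(t)\|_\infty\,dt,
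\end{equation}
where $\kappa=\|\nabla u\|_{L^2}^2+\|\omega\|_{W^{1,1}}+\|\nabla_\Gamma p_0\|_{L^1}$. By Theorem \ref{thm:pressure} and \eqref{eq:omlow}, $\|\kappa\|_{L^1}\lesssim K$.

\medskip
{\em Step 2: Reflection.} Using a partition of unity and local orthonormal frames, we write $\omega=\sum_\ell(X_\ell\cdot\omega)e_\ell$. Here the sum is finite, $X_\ell$ and $e_\ell$ are smooth, and each $X=X_\ell$ is of one of the following types:
\begin{enumerate}[(a)]
\item $X$ has compact support in $\dom$;
\item $X$ is supported in a boundary chart and is tangential on $\Gamma$;
\item $X$ is supported in a boundary chart and is a multiple of $n$.
\end{enumerate}
In case (a), Lemma \ref{lem:scalar} applies directly to $W=w$. In case (b), \eqref{eq:comp} holds for all $\varphi$. In case (c) it holds for all $\varphi$ which vanish on $\Gamma$, and $w$ has trace zero.

In cases (b) and (c) we pass to local normal coordinates $(x_1,x_2,y)$. Let $\rho$ be the density of the volume element, $a$ the inverse metric and $v$ the vector of coordinates of $u$. Note that $a$ has no entries coupling $x$ and $y$. Put $W=\rho w$. Then
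\[
\rho\,a\nabla w\cdot\nabla\varphi=a\nabla W\cdot\nabla\varphi-w\,a\nabla\rho\cdot\nabla\varphi .
\]
After an integration by parts, the last term contributes $O(\|\omega\|_{W^{1,1}}\|\varphi\|_\infty)$.

We extend $a$, $v_1$ and $v_2$ evenly in $y$, and $v_3$ oddly. We extend $W$ evenly in case (b) and oddly in case (c). Then $a$ is Lipschitz, $v\in L^2(0,T;H^1)$ and $W\in L^1(0,T;W^{1,1})$. Away from the support of $W$ we modify $a$ and cut off $v$, so that both are defined on $\R^3$. Applying \eqref{eq:comp} to $\varphi(t,x,y)\pm\varphi(t,x,-y)$, we obtain \eqref{eq:weak}.

\medskip
{\em Step 3: Conclusion.} In all three cases $M\lesssim K$ and $\|W\|_{L^2}\lesssim K^{1/2}$. Lemma \ref{lem:scalar} gives $\|W\|_{L^\infty(0,T;L^1)}\lesssim K$ and $\|\nabla W\|_{L^{4/3,4}}\lesssim K^{3/4}$. Summing over $\ell$, the first bound proves \eqref{it:L1}.

By \eqref{eq:omlow}, $\|\omega\|_{L^{4/3}(Q)}\le\|\omega\|_{L^1(Q)}^{1/2}\|\omega\|_{L^2(Q)}^{1/2}\lesssim K^{3/4}$. Hence the second bound gives $\|\nabla\omega\|_{L^{4/3,4}(Q)}\lesssim K^{3/4}$. Finally, $-\Delta u=\curl\omega$ with $u=0$ on $\Sigma$. The operator $\nabla^2(-\Delta_{\rm Dir})^{-1}$ is bounded on $L^r(Q)$ for all $r\in(1,\infty)$, and so on $L^{4/3,4}(Q)$ by interpolation. This proves \eqref{it:D2}.\qed

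\section{The wall shear stress}\label{sec:wall}

Throughout this section $\lambda$ ranges over the dyadic numbers $2^j$, $j\in\Z$.

\subsection{An estimate in one variable}
The pressure will enter through a fractional integral in time. We control it by the following lemma.

\begin{lemma}\label{lem:1d}
Let $N$ be a finite positive measure on $\R$ and let $k_\lambda(s)=s^{-1/2}e^{-\lambda s}\mathbf 1_{s>0}$. Then
\[
\sum_\lambda\lambda^{3/2}\,|\{k_\lambda*N>2\lambda\}|\lesssim N(\R).
\]
\end{lemma}

\begin{proof}
Fix $\lambda$ and let $I$ range over the half-open dyadic intervals of length $1/\lambda$. Put
\[
m_I=N(I),\qquad\theta_I=m_I|I|^{1/2},\qquad F_I=k_\lambda*(\mathbf 1_IN),\qquad E_I(t)=e^{\lambda\dist(t,I)}.
\]
By Minkowski's inequality,
\[
\int F_I^{3/2}E_I^{1/2}\lesssim m_I^{3/2}\lambda^{-1/4}=m_I\theta_I^{1/2}.
\]
By the Cauchy--Schwarz inequality,
\[
\lambda\int F_I^{1/2}\le\lambda\Big(\int F_IE_I^{1/2}\Big)^{1/2}\Big(\int E_I^{-1/2}\Big)^{1/2}\lesssim m_I^{1/2}\lambda^{1/4}=m_I\theta_I^{-1/2}.
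\]

Let $F=\sum_{\theta_I\le1}F_I$ and $F'=\sum_{\theta_I>1}F_I$. Since $\sum_IE_I^{-1}\lesssim1$, H\"older's inequality gives $F^{3/2}\lesssim\sum_{\theta_I\le1}F_I^{3/2}E_I^{1/2}$. Also $(F')^{1/2}\le\sum_{\theta_I>1}F_I^{1/2}$. By Chebyshev's inequality,
\[
\lambda^{3/2}|\{k_\lambda*N>2\lambda\}|\le\int F^{3/2}+\lambda\int(F')^{1/2}\lesssim\sum_{|I|=1/\lambda}m_I\min\{\theta_I,\theta_I^{-1}\}^{1/2}.
\]
The sum of the right-hand side over $\lambda$ equals $\int\sum_{I\ni t}\min\{\theta_I,\theta_I^{-1}\}^{1/2}\,dN(t)$. Passing from $I$ to its parent multiplies $\theta_I$ by at least $\sqrt2$. Hence the inner sum is bounded uniformly in $t$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:wall}}
Let $K_1=K+\|u_0\|_{H^1}$, and note that $\|\omega_0\|_\M\lesssim\|u_0\|_{H^1}$. Since $\partial_nu$ is tangential, it suffices to estimate $\tau=X\cdot\partial_nu$ for a smooth tangent field $X$ on $\Gamma$. We will show that
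\begin{equation}\label{eq:goal}
\sum_\lambda\lambda^{3/2}\,|\{(t,x)\in\Sigma:|\tau|>5\lambda\}|\lesssim K_1,
\end{equation}
which gives $\int_\Sigma|\tau|^{3/2}\lesssim K_1$. All functions of time are extended by zero outside $(0,T)$.

\medskip
{\em Step 1: A splitting which depends on $\lambda$.} Let $w=\chi J^{1/2}X\cdot u$. Then $w=0$ and $w_y=\tau$ at $y=0$. By Lemmas \ref{lem:low} and \ref{lem:model}, together with \eqref{eq:hardy} and \eqref{eq:coord},
\[
(\partial_t-\Delta_0)w=g-X(\chi p),\qquad\|g/y\|_{L^1}\lesssim K .
\]
Let $h_0=X\cdot u_0|_\Gamma$ and $g_0=w|_{t=0}-\chi h_0$. By the trace theorem and Hardy's inequality,
\[
\|h_0\|_{H^{1/2}(\Gamma)}+\|g_0/y\|_{L^1}\lesssim\|u_0\|_{H^1}.
\]

Put $\tilde p=\chi p-\sP_yp_0$. We add $\lambda w$ to both sides of the equation for $w$, apply Duhamel's formula with the Dirichlet heat kernel, and take the normal derivative at $y=0$. This gives $\tau=\tau_1+\tau_2+\tau_3$ on $\Sigma$, where
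\begin{gather*}
\tau_1=\lambda\int_0^\infty\sH_y^\lambda w(y)\,dy,\qquad
\tau_2=\int_0^\infty\sH_y^\lambda\big(g+\delta_0\otimes g_0-X\tilde p\big)(y)\,dy,\\
\tau_3=\int_0^\infty\sH_y^\lambda\big(\chi(y)\,\delta_0\otimes h_0-X\sP_yp_0\big)\,dy,
\end{gather*}
and $\delta_0$ is the Dirac measure at $t=0$.

\medskip
{\em Step 2: The term $\tau_1$.} Let $G=(\int_0^\infty|w_y|^2dy)^{1/2}$. Then $\|G\|_{L^2(\Sigma)}^2\lesssim K$ and $|w(y)|\le y^{1/2}G$. The positive operator $S_\lambda=\lambda\int_0^\infty y^{1/2}\sH^\lambda_y\,dy$ has norm at most $\lambda^{1/4}$ on $L^1$ and on $L^\infty$. Hence
\[
|\tau_1|\le S_\lambda G\le\lambda+S_\lambda(G\mathbf 1_{G>\lambda^{3/4}}).
\]
By Chebyshev's inequality,
\[
\sum_\lambda\lambda^{3/2}|\{|\tau_1|>2\lambda\}|\le\sum_\lambda\lambda^{3/4}\int_{G>\lambda^{3/4}}G\lesssim\int_\Sigma G^2\lesssim K .
\]

\medskip
{\em Step 3: The term $\tau_2$.} By Chebyshev's inequality it suffices to show that $\sum_\lambda\lambda^{1/2}\|\tau_2\|_{L^1}\lesssim K_1$. We use
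\begin{equation}\label{eq:sum}
\sum_\lambda\lambda^{1/2}e^{-y\sqrt{\lambda/2}}\lesssim y^{-1}.
\end{equation}
This immediately bounds the contributions of $g$ and $g_0$ by $\|g/y\|_{L^1}+\|g_0/y\|_{L^1}$.

To treat $\tilde p$, let $\pi=-\Delta_0(\chi p)$. Theorem \ref{thm:main} \eqref{it:p} gives $\|\pi\|_{L^1}\lesssim K$. The function $\tilde p$ solves $-\Delta_0\tilde p=\pi$ with boundary value zero. Expanding in eigenfunctions of $\Lambda$, we find
\[
\tilde p(y)=\int_0^\infty\mathsf G(y,y')\pi(y')\,dy',\qquad\mathsf G(y,y')=\frac12\int_{|y-y'|}^{y+y'}\sP_r\,dr .
\]
By \eqref{eq:k}, \eqref{eq:PH} and \eqref{eq:dual},
\[
\|\sH^\lambda_yX\sP_r\|_{L^1\to L^1}\lesssim e^{-y\sqrt{\lambda/2}}\min\{y^{-1},r^{-1}\}.
\]
The interval of integration in $\mathsf G$ has length $2\min\{y,y'\}$; this is the zero of order one of the Dirichlet kernel. Distinguishing the cases $y'\le2y$ and $y'>2y$, we obtain
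\[
\|\sH_y^\lambda X\mathsf G(y,y')\|_{L^1\to L^1}\lesssim e^{-y\sqrt{\lambda/2}}\min\{y/y',y'/y\}.
\]
By \eqref{eq:sum}, the contribution of $\tilde p$ is therefore at most a multiple of
\[
\|\pi\|_{L^1}\,\sup_{y'>0}\int_0^\infty\min\{y/y',y'/y\}\,\frac{dy}{y}=2\|\pi\|_{L^1}\lesssim K .
\]

\medskip
{\em Step 4: The term $\tau_3$.} Put
\[
N_0=\sup_{s>0}|e^{-s\Lambda^2}h_0|,\qquad N_1(t)=\sup_{s,y>0}|e^{-s\Lambda^2}X\sP_yp_0(t)| .
\]
By Lemma \ref{lem:max} and Theorem \ref{thm:pressure}, $\|N_1\|_{L^1(\Sigma)}\lesssim K$. By the spectral theorem,
\[
\|N_0\|_{L^1(\Gamma)}\lesssim\int_0^\infty\|\Lambda^2e^{-s\Lambda^2}h_0\|_{L^2(\Gamma)}\,ds\lesssim\|h_0\|_{H^{1/2}(\Gamma)}.
\]
For $x\in\Gamma$ consider the measure $N_x=N_0(x)\delta_0+N_1(t,x)\,dt$ on $\R$. Since $\int_0^\infty k(s,y)\,dy\le s^{-1/2}$, we have $|\tau_3(t,x)|\le(k_\lambda*N_x)(t)$. We apply Lemma \ref{lem:1d} for almost every $x$ and integrate over $\Gamma$. This gives
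\[
\sum_\lambda\lambda^{3/2}|\{|\tau_3|>2\lambda\}|\lesssim\int_\Gamma N_x(\R)\,dx\lesssim K_1 .
\]
Steps 2--4 together prove \eqref{eq:goal}.\qed

\medskip
For suitable weak solutions, \cite{VY1} gives $\nabla^2u\in L^{4/3,r}$ locally in the interior for every $r>\frac43$. We do not reach these second indices up to the boundary, and we have not tried to minimize the smoothness of $\Gamma$. This leaves the following questions.

\begin{problem}\
\begin{enumerate}[(1)]
\item Decide whether every weak solution of \eqref{eq:NS} with smooth initial value satisfies $\nabla^2u\in L^{4/3}(Q)$.
\item Determine the minimal regularity of $\Gamma$ under which Theorems \ref{thm:main} and \ref{thm:wall} remain true.
\end{enumerate}
\end{problem}

\end{document}
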